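\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\holim}{holim}

\def\U{\mathcal{U}}
\def\g{\mathfrak{g}}
\def\fs{\mathfrak{s}}
\def\fd{\mathfrak{d}}
\def\fk{\mathfrak{k}}
\def\fr{\mathfrak{r}}

\begin{document}

\title{On Enveloping Algebras, Completions, and the Isomorphism Problem in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

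\maketitle

\begin{abstract}
\noindent
We show that a Lie algebra over a field of characteristic zero is not determined by its universal enveloping algebra. Over every such field we construct families of finitely presented Lie algebras, depending on any prescribed number of parameters, whose members are pairwise non-isomorphic and have isomorphic enveloping algebras. By a theorem of Campos, Petersen, Robert-Nicoud and Wierstra, the enveloping algebra does determine the homotopy completion of a Lie algebra, that is, the limit of its Goodwillie tower. Our examples show that the completion cannot be removed from their theorem. The examples are infinite dimensional, and we prove that over an algebraically closed field only countably many finite dimensional Lie algebras can share an enveloping algebra.

\vspace{10pt}

\noindent
MSC: 17B35, 16S30, 18M70
\end{abstract}

\section{Introduction}

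The Poincar\'e-Birkhoff-Witt (PBW) theorem is among the oldest splitting theorems in algebra. For a Lie algebra $L$ over a field $k$ of characteristic zero, with universal enveloping algebra $\U L$, it says that symmetrization is an isomorphism of $L$-modules
$$\Sym(L) \stackrel{\cong}{\longrightarrow} \U L.$$
In particular, $L$ is a direct summand of $\U L$.

McCarthy and Minasian~\cite{McMin} placed this theorem, together with those of Leray and of Hochschild, Kostant and Rosenberg, under a single criterion for splitting the Goodwillie tower of the forgetful functor on algebras over an operad. Such a criterion is proved one layer at a time, so what it identifies is the limit of the tower. To get back to the algebra itself, they assume that it is \emph{complete}, i.e.\ equivalent to that limit. Two questions suggest themselves. Is the PBW splitting strong enough to recover $L$ from the associative algebra $\U L$? And if it recovers the limit of the tower, is completeness really needed to conclude, or is it only a feature of the method?

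The first question is the classical \emph{isomorphism problem} for enveloping algebras, recorded by Bergman in~\cite{Bergman}: if $\U L$ and $\U L'$ are isomorphic as associative algebras, must $L$ and $L'$ be isomorphic? In positive characteristic the answer is negative. Finite dimensional examples can be found in~\cite{RU} and~\cite{SU}, and Mikhalev, Umirbaev and Zolotykh~\cite{MUZ} found a non-free Lie algebra whose enveloping algebra is free. In characteristic zero, all the results we know of point the other way. The answer is positive in dimension three (\cite{Malcolmson},~\cite{CKL}) and for nilpotent Lie algebras of dimension at most six (\cite{SU}). The strongest result is due to Campos, Petersen, Robert-Nicoud and Wierstra~\cite{CPRW}. They use the PBW splitting to prove that $\U L$ determines the homotopy completion of $L$, for every $L$, and they deduce a positive answer for nilpotent Lie algebras. To our knowledge, no counterexample in characteristic zero, of any dimension, has been given before.

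Our main result is that the answer is negative, and that it fails in families.

\begin{theorem}
\label{th:main}
Let $k$ be a field of characteristic zero and let $n \geq 1$. There are finitely presented Lie algebras $L_\lambda$ over $k$, indexed by $\lambda \in (k^\times)^n$, such that

{\bf 1.} the enveloping algebras $\U L_\lambda$ are all isomorphic as augmented associative $k$-algebras, and

{\bf 2.} $L_\lambda$ is not isomorphic to $L_\mu$ when $\lambda \neq \mu$.
\end{theorem}

This settles the second question as well. By~\cite{CPRW}, the $L_\lambda$ all have the same homotopy completion, so the passage to the completion in that theorem loses information which $\U L$ cannot restore. The Lie algebras and the isomorphisms are explicit. The smallest examples have $22$ generators, and each isomorphism is a composite of three substitutions.

We describe the idea. Each $L_\lambda$ contains a copy of $\g = \mathfrak{sl}_2$ and a $\g$-module $\g \otimes k[z]$. The parameters record how this module is identified with $\g$ at a few points of the $z$-line. To change them by a Lie algebra isomorphism, one would need a unit of $k[z]$ with prescribed values at these points, and the units of $k[z]$ are constant. In $\U L_\lambda$ there is another way to proceed. The anticommutators $x_1x_2+x_2x_1$ of elements of $\g$ generate the augmentation ideal of $\U\g$. Hence, once some spare generators indexed by $\Sym^2 \g$ are added, rescaling $\g$ can be written as a product of elementary substitutions, in the manner of Whitehead's lemma (see~\cite{Milnor}). Elementary substitutions, unlike scalars, can be interpolated along the $z$-line. The argument has no counterpart inside $L_\lambda$, since the Lie bracket vanishes on symmetric tensors.

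Our Lie algebras are infinite dimensional, and they are not residually nilpotent. We do not settle the isomorphism problem for finite dimensional Lie algebras, nor for residually nilpotent ones. We do show that infinite dimensionality is forced on any family like ours.

\begin{theorem}
\label{th:finite}
Let $k$ be algebraically closed of characteristic zero, and let $A$ be an associative $k$-algebra. Up to isomorphism, there are at most countably many finite dimensional Lie algebras $L$ with $\U L \cong A$.
\end{theorem}

Here is an outline. Section~\ref{sec:split} recalls the PBW splitting and the theorem of~\cite{CPRW}, and records an identity in $\U\g$. The Lie algebras $L_\lambda$ are constructed in Section~\ref{sec:lie}. Their enveloping algebras are shown to be isomorphic in Section~\ref{sec:env}. In Section~\ref{sec:class} we classify the $L_\lambda$ up to isomorphism, finish the proof of Theorem~\ref{th:main}, and draw some consequences. Theorem~\ref{th:finite} is proved in Section~\ref{sec:finite}. Section~\ref{sec:last} contains the proof of a technical lemma used in Section~\ref{sec:class}.

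\section{Splittings and Completions}
\label{sec:split}

Throughout, $k$ is a field of characteristic zero, and everything is linear over $k$. In an associative algebra we write $[p,q]=pq-qp$ and $\{p,q\}=pq+qp$. A Lie algebra $L$ acts on $\U L$ by commutators. We need the PBW splitting in the following form (see Section 2.4 of~\cite{Dixmier}).

\begin{proposition}
\label{prop:pbw}
For every Lie algebra $L$ there is a linear map $\pi: \U L \to L$ which is the identity on $L$ and satisfies $\pi[x,p]=[x,\pi p]$ for $x \in L$ and $p \in \U L$.
\end{proposition}

The \emph{homotopy completion} of a differential graded Lie algebra $L$ is
$$L^{\wedge} = \holim_n \, Q/Q^{n},$$
where $Q \to L$ is a cofibrant replacement and $Q^n$ is the $n$'th term of the lower central series of $Q$. The tower $\{Q/Q^n\}$ is the case of the Lie operad of the tower $\{I/I^n\}$ considered in~\cite{McMin}. It is studied for general operads by Harper and Hess~\cite{HH}, and it is a model for the Goodwillie tower of the forgetful functor (see also~\cite{KP}).

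\begin{theorem}[Campos-Petersen-Robert-Nicoud-Wierstra,~\cite{CPRW}]
\label{th:cprw}
Let $L$ and $L'$ be differential graded Lie algebras over $k$. If $\U L$ and $\U L'$ are quasi-isomorphic as associative differential graded algebras, then $L^\wedge$ and $(L')^\wedge$ are quasi-isomorphic as differential graded Lie algebras.
\end{theorem}

We quote this theorem for comparison, and none of our proofs depends on it.

From now on $\g=\mathfrak{sl}_2(k)$. Let $\{e_i\}$ and $\{e^i\}$ be bases of $\g$ which are dual under the Killing form. The tensor $\sum_i e_i \otimes e^i$ is $\g$-invariant, and the Casimir operator of the Killing form acts as the identity on the adjoint representation:
$$\sum_i \, [e^i,[e_i,x]] = x \qquad (x \in \g).$$
We will also use that $\End_\g(\g)=k$, and that $\Sym^2 \g$ is the sum of two simple modules, of dimensions $5$ and $1$. In particular, $\Sym^2\g$ contains no copy of $\g$.

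The next lemma recovers $\g$ from its anticommutators in an equivariant way.

\begin{lemma}
\label{lem:jordan}
For every $x \in \g$, the following identity holds in $\U\g$:
$$\sum_i \Big( \{x,\{e^i,e_i\}\} - \{e_i,\{e^i,x\}\} \Big) = x.$$
\end{lemma}

\begin{proof}
In any associative algebra there is the identity, familiar from the theory of Jordan algebras,
$$\{p,\{q,r\}\}-\{r,\{q,p\}\} = prq+qrp-rpq-qpr = [[p,r],q].$$
For $p=x$, $q=e^i$ and $r=e_i$, the right hand side is $[[x,e_i],e^i]=[e^i,[e_i,x]]$. Now sum over $i$.
\end{proof}

\section{The Lie Algebras $L_\lambda$}
\label{sec:lie}

Fix a non-empty finite set $\Sigma$ of integers and a function $\lambda: \Sigma \to k^\times$, written $a \mapsto \lambda_a$. In this section we build a Lie algebra out of these data as an iterated semidirect product, and then give a finite presentation of it.

Let $\g'$ be a second copy of $\mathfrak{sl}_2(k)$, and put $\fs = \g \times \g'$. Consider the $12$-dimensional $\fs$-module
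$$W = \g \oplus \Sym^2 \g \oplus \g'.$$
To distinguish elements of $W$ from elements of $\fs$, we denote the elements of the three summands by $y(x)$, $w(q)$ and $y'(x')$, where $x \in \g$, $q \in \Sym^2\g$ and $x' \in \g'$. For $a \in \Sigma$, define a map of $\fs$-modules $c^\lambda_a : W \to \fs$ by
\begin{equation}
\label{eq:c}
c^\lambda_a(y(x)) = \lambda_a x, \qquad c^\lambda_a(w(q)) = 0, \qquad c^\lambda_a(y'(x')) = x'.
\end{equation}

Let $N = W \otimes k[z]$, with $\fs$ acting on the first factor, and identify $W$ with $W \otimes 1$. Let $F$ be the free Lie algebra on the vector space $N$, and let $M = F \rtimes \fs$. Thus $M$ is generated by the Lie algebra $\fs$ and the vector space $N$, subject only to the relations $[s,v]=s \cdot v$ for $s \in \fs$ and $v \in N$. It follows that every map of $\fs$-modules $N \to M$ extends uniquely to a derivation of $M$ which vanishes on $\fs$. In this way we obtain derivations $T$, $Z$ and $D_a$, for $a \in \Sigma$, with
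$$T(u \otimes f) = u \otimes f, \qquad Z(u \otimes f) = u \otimes zf, \qquad D_a(u \otimes f) = f(a)\, c^\lambda_a(u)$$
for $u \in W$ and $f \in k[z]$. The commutator of two of these derivations again vanishes on $\fs$, so it can be computed on $N$. Since $D_a(N) \subset \fs$, we find
\begin{equation}
\label{eq:d}
[T,Z]=0, \qquad [T,D_a]=-D_a, \qquad [Z,D_a]=-aD_a, \qquad [D_a,D_b]=0.
\end{equation}
Let $\fd$ be the Lie algebra with basis $T$, $Z$, $D_a$ $(a \in \Sigma)$ and brackets~\eqref{eq:d}. We have just defined an action of $\fd$ on $M$ by derivations.

\begin{definition}
$L_\lambda$ is the semidirect product $M \rtimes \fd$.
\end{definition}

The subalgebra $\fk = \fs \times \fd$ of $L_\lambda$ has dimension $8+|\Sigma|$ and does not depend on $\lambda$. The Lie algebra $L_\lambda$ is graded by the eigenvalues of $\ad T$. Its homogeneous pieces are
\begin{equation}
\label{eq:grading}
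L^{(-1)} = \bigoplus_{a \in \Sigma} k D_a, \qquad L^{(0)} = \fs \times (kZ \oplus kT), \qquad L^{(1)}=N, \qquad \bigoplus_{j \geq 1} L^{(j)} = F.
\end{equation}

\begin{proposition}
\label{prop:pres}
$L_\lambda$ is generated by the Lie algebra $\fk$ and the vector space $W$, subject only to the relations
\begin{equation}
\label{eq:rel}
[s,u]=s \cdot u, \qquad [T,u]=u, \qquad [D_a,u]=c^\lambda_a(u) \qquad (s \in \fs,\ u \in W,\ a \in \Sigma).
\end{equation}
In particular, it is finitely presented, on $20+|\Sigma|$ generators.
\end{proposition}

\begin{proof}
Let $P$ be the Lie algebra with this presentation. The relations hold in $L_\lambda$, so there is a homomorphism $P \to L_\lambda$. To construct its inverse, define $\iota: N \to P$ by $\iota(u \otimes f) = f(\ad Z)u$. Since $Z$ commutes with $\fs$, this is a map of $\fs$-modules. Together with the inclusion of $\fs$, it defines a homomorphism $\iota: M \to P$.

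We claim that $\iota(\delta m)=[\delta,\iota(m)]$ for $\delta \in \fd$ and $m \in M$. It is enough to check this for $m \in \fs$, where both sides vanish, and for $m=u \otimes f$. For $\delta=Z$ it holds by definition, and for $\delta=T$ it follows from $[T,Z]=0$ and $[T,u]=u$. Finally, $[D_a,Z]=aD_a$ gives
\begin{equation}
\label{eq:shift}
\ad D_a \circ f(\ad Z) = f(\ad Z + a) \circ \ad D_a.
\end{equation}
As $\ad Z$ kills $c^\lambda_a(u)$, we get $[D_a, f(\ad Z)u]=f(a)c^\lambda_a(u)$, which proves the claim.

Thus $\iota$ extends to a homomorphism $M \rtimes \fd \to P$. The two composites are the identity on $\fk$ and on $W$, and these generate both $P$ and $L_\lambda$.
\end{proof}

\section{Isomorphisms of Enveloping Algebras}
\label{sec:env}

In this section we prove that $\U L_\lambda$ does not depend on $\lambda$. The isomorphisms pass through algebras whose relations are not Lie relations, so we begin by enlarging the class of presentations under consideration.

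\begin{definition}
Let $\gamma = (\gamma_a)_{a \in \Sigma}$ be a family of maps of $\fs$-modules $\gamma_a: W \to \U\fs$. Define $A(\gamma)$ to be the associative algebra generated by the algebra $\U\fk$ and the vector space $W$, subject to the relations
$$[s,u]=s \cdot u, \qquad [T,u]=u, \qquad [D_a,u]=\gamma_a(u) \qquad (s \in \fs,\ u \in W,\ a \in \Sigma).$$
\end{definition}

By Proposition~\ref{prop:pres}, we have $\U L_\lambda = A(c^\lambda)$.

We regard $\U\fs \otimes W \otimes \U\fs$ as an $\fs$-module, using the tensor product of the given action on $W$ and the adjoint actions on the outer factors. Each $\gamma_a$ extends to a map of $\fs$-modules
$$\widehat\gamma_a : \U\fs \otimes W \otimes \U\fs \to \U\fs, \qquad p \otimes u \otimes r \mapsto p\, \gamma_a(u)\, r.$$
The following lemma is the analogue of an elementary row operation.

\begin{lemma}
\label{lem:elem}
Let $W = W' \oplus W''$ be a decomposition of $\fs$-modules, let
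$$\epsilon: W' \to \U\fs \otimes W'' \otimes \U\fs$$
be a map of $\fs$-modules, and let $(t_a)_{a \in \Sigma}$ be scalars. Given $\gamma$, define $\gamma'$ by
$$\gamma'_a|_{W'} = \gamma_a|_{W'} + t_a\, \widehat\gamma_a \circ \epsilon, \qquad \gamma'_a|_{W''} = \gamma_a|_{W''}.$$
Then there is an isomorphism $A(\gamma') \to A(\gamma)$ which is the identity on $\U\fk$ and takes $W$ into the two-sided ideal generated by $W$.
\end{lemma}

\begin{proof}
Choose $f \in k[z]$ with $f(a)=t_a$ for all $a \in \Sigma$. For $u \in W'$, let $\bar\epsilon(u) \in A(\gamma)$ be the image of $\epsilon(u)$ under multiplication. Commutators are derivations, and $T$ and $D_a$ commute with $\U\fs$. Hence
$$[s,\bar\epsilon(u)] = \bar\epsilon(s \cdot u), \qquad [T,\bar\epsilon(u)] = \bar\epsilon(u), \qquad [D_a,\bar\epsilon(u)] = \widehat\gamma_a(\epsilon(u)).$$
Put $E(u) = f(\ad Z)\bar\epsilon(u)$. The operator $\ad Z$ commutes with $\ad s$ and $\ad T$, and it vanishes on $\U\fs$. Using~\eqref{eq:shift}, we obtain
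$$[s,E(u)] = E(s \cdot u), \qquad [T,E(u)] = E(u), \qquad [D_a,E(u)] = t_a\, \widehat\gamma_a(\epsilon(u)).$$
Therefore the elements $u+E(u)$ for $u \in W'$, together with $W''$ and $\U\fk$, satisfy the defining relations of $A(\gamma')$. This gives a homomorphism $A(\gamma') \to A(\gamma)$.

Since $\gamma'$ and $\gamma$ agree on $W''$, we have $\widehat{\gamma}'_a \circ \epsilon = \widehat\gamma_a \circ \epsilon$. So the same construction, applied to $\gamma'$ and $-f$, gives a homomorphism $A(\gamma) \to A(\gamma')$ with $u \mapsto u-E(u)$. The expression $E(u)$ involves only $\U\fk$ and $W''$, which both homomorphisms fix. Hence they are inverse to each other.
\end{proof}

\begin{theorem}
\label{th:env}
For any two functions $\lambda,\mu: \Sigma \to k^\times$, there is an isomorphism of augmented associative algebras $\U L_\lambda \cong \U L_\mu$.
\end{theorem}

\begin{proof}
We introduce an intermediate family $b^\lambda$, given by
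$$b^\lambda_a(y(x)) = \lambda_a x, \qquad b^\lambda_a(w(x_1x_2)) = \{x_1,x_2\}, \qquad b^\lambda_a(y'(x')) = x'.$$
It differs from $c^\lambda$ only on the summand $\Sym^2\g$.

First we compare $c^\lambda$ with $b^\lambda$. In Lemma~\ref{lem:elem}, take $\gamma=c^\lambda$, $W' = \Sym^2\g$, $W''=\g \oplus \g'$, $t_a = \lambda_a^{-1}$, and
$$\epsilon(w(x_1x_2)) = x_1 \otimes y(x_2) \otimes 1 + x_2 \otimes y(x_1) \otimes 1.$$
This is a map of $\fs$-modules, and $\widehat\gamma_a(\epsilon(w(x_1x_2))) = \lambda_a\{x_1,x_2\}$. Thus $\gamma'=b^\lambda$, and so $A(c^\lambda) \cong A(b^\lambda)$.

Next we compare $b^\lambda$ with $b^\mu$. For $p \in \g$ and $u \in W$, abbreviate $p \otimes u \otimes 1 + 1 \otimes u \otimes p$ to $\langle p,u \rangle$. In Lemma~\ref{lem:elem}, take $\gamma = b^\lambda$, $W'=\g$, $W''=\Sym^2\g \oplus \g'$, $t_a=\mu_a-\lambda_a$, and
$$\epsilon(y(x)) = \sum_i \Big( \langle x, w(e^i e_i) \rangle - \langle e_i, w(e^i x) \rangle \Big).$$
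This is a map of $\fs$-modules because $\sum_i e_i \otimes e^i$ is invariant. By Lemma~\ref{lem:jordan}, we have $\widehat\gamma_a(\epsilon(y(x))) = x$. Thus $\gamma'=b^\mu$, and so $A(b^\lambda) \cong A(b^\mu)$.

Applying the first step to $\mu$ as well, we arrive at
$$\U L_\lambda = A(c^\lambda) \cong A(b^\lambda) \cong A(b^\mu) \cong A(c^\mu) = \U L_\mu.$$
The composite is the identity on $\U\fk$ and takes $W$ into the ideal generated by $W$. Hence it respects the augmentations.
\end{proof}

\section{Isomorphisms of Lie Algebras}
\label{sec:class}

\subsection{The Classification}

We now determine which of the $L_\lambda$ are isomorphic. The first task is to recognize the grading~\eqref{eq:grading} from the Lie algebra structure alone. Call an element $x$ of a Lie algebra \emph{locally finite} if, for every element $v$, the elements $(\ad x)^m v$ with $m \geq 0$ span a finite dimensional space. The proof of the following lemma is deferred to Section~\ref{sec:last}.

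\begin{lemma}
\label{lem:tech}
The locally finite elements of $L_\lambda$ span the subalgebra $\fk_0 = \fs \times (kT \oplus L^{(-1)})$.
\end{lemma}

\begin{theorem}
\label{th:class}
$L_\lambda$ and $L_\mu$ are isomorphic if and only if there are a scalar $\kappa \in k^\times$ and an invertible affine map $\theta: k \to k$ with $\theta(\Sigma)=\Sigma$, such that
$$\lambda_a = \kappa\, \mu_{\theta(a)} \qquad \text{for all } a \in \Sigma.$$
\end{theorem}

\begin{proof}
Suppose first that $\kappa$ and $\theta$ are given, and write $\theta^{-1}(z)=\alpha z+\beta$. Consider the assignment
$$Z \mapsto \alpha Z+\beta T, \qquad D_a \mapsto D_{\theta(a)}, \qquad y(x) \mapsto \kappa\, y(x),$$
which fixes $\fs$, $T$ and the other two summands of $W$. It respects the relations~\eqref{eq:d} and~\eqref{eq:rel}, and it has an inverse of the same form. By Proposition~\ref{prop:pres}, it defines an isomorphism $L_\lambda \to L_\mu$.

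Conversely, let $\phi: L_\lambda \to L_\mu$ be an isomorphism. We analyze it in four steps.

\medskip
{\bf Step 1.} \emph{We may assume that $\phi(T)=T$.} By Lemma~\ref{lem:tech}, $\phi$ preserves $\fk_0$. It therefore preserves the solvable radical $\fr = kT \oplus L^{(-1)}$ of $\fk_0$, the derived algebra $[\fr,\fr]=L^{(-1)}$, and the centralizer $\fs$ of $\fr$ in $\fk_0$. Since $\ad T$ acts on $L^{(-1)}$ by $-1$, so does $\ad \phi(T)$. Hence $\phi(T)=T+d$ for some $d \in L^{(-1)}$.

The derivation $\ad d$ lowers degrees, so it is locally nilpotent, and $\exp(\ad d)$ is an automorphism of $L_\mu$. It takes $T$ to $T+[d,T]=T+d$. After replacing $\phi$ by $\exp(-\ad d) \circ \phi$, we have $\phi(T)=T$. Then $\phi$ preserves the grading~\eqref{eq:grading}, and it still preserves $\fs$.

\medskip
{\bf Step 2.} \emph{The effect on $\fd$.} The center of $L^{(0)}$ is $kZ \oplus kT$, so $\phi(Z)=\alpha Z+\beta T$ with $\alpha \neq 0$. Let $\theta$ be the inverse of the affine map $z \mapsto \alpha z+\beta$. The element $\phi(D_a)$ of $L^{(-1)}$ is an eigenvector of $\ad(\alpha Z+\beta T)$ with eigenvalue $-a$. On the basis vector $D_b$, this operator has eigenvalue $-(\alpha b+\beta)$, and these eigenvalues are distinct. Hence $\theta(\Sigma)=\Sigma$, and
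$$\phi(D_a)=\nu_a D_{\theta(a)} \qquad \text{for some } \nu_a \in k^\times.$$

\medskip
{\bf Step 3.} \emph{The effect on $N$.} The restriction $\sigma$ of $\phi$ to $\fs$ permutes the two simple ideals $\g$ and $\g'$. We have $\phi(N)=N$ and $\phi(s \cdot v)=\sigma(s) \cdot \phi(v)$. Now $N$ contains a simple $\g$-module of dimension $5$, but no simple $\g'$-module of that dimension. So $\sigma$ preserves each of $\g$ and $\g'$.

The subspace $y(\g) \otimes k[z]$ is the sum of all the $3$-dimensional simple $\g$-submodules of $N$, because $\Sym^2\g$ contains none. Hence $\phi$ maps it onto itself. Since $\End_\g(\g)=k$, there is a linear bijection $\psi$ of $k[z]$ such that
$$\phi(y(x) \otimes f) = y(\sigma x) \otimes \psi(f).$$
From $\phi(Z)=\alpha Z+\beta T$ we get $\psi(zf)=(\alpha z+\beta)\psi(f)$, and therefore $\psi(f)=f(\alpha z+\beta)\psi(1)$. As $\psi$ is surjective, $\psi(1)$ is a unit of $k[z]$, that is, a constant $\rho \in k^\times$. The same argument applies to $\g'$. We conclude that there are $\rho,\rho' \in k^\times$ with
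$$\phi(y(x))=\rho\, y(\sigma x), \qquad \phi(y'(x'))=\rho'\, y'(\sigma x').$$

\medskip
{\bf Step 4.} \emph{The parameters.} Apply $\phi$ to the relations $[D_a,y(x)]=\lambda_a x$ and $[D_a,y'(x')]=x'$ of $L_\lambda$, and evaluate the left hand sides in $L_\mu$. This gives
$$\nu_a\, \rho\, \mu_{\theta(a)}=\lambda_a, \qquad \nu_a\, \rho'=1.$$
Hence $\lambda_a=\kappa\mu_{\theta(a)}$ for all $a$, with $\kappa=\rho/\rho'$.
\end{proof}

\begin{example}
\label{ex:two}
Take $\Sigma=\{0,1\}$, and write $L(t)$ for the Lie algebra with $\lambda_0=1$ and $\lambda_1=t$. It has $22$ generators. The only affine symmetries of $\Sigma$ are the identity and $z \mapsto 1-z$. So $L(t) \cong L(t')$ if and only if $t'=t$ or $t'=t^{-1}$. In particular, $L(1)$ and $L(2)$ are non-isomorphic Lie algebras with isomorphic enveloping algebras.
\end{example}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The case $n=1$ follows from the case $n=2$ by passing to a subfamily, so let $n \geq 2$. Take $\Sigma=\{0,1,3,\dots,2^n-1\}$, and consider the functions $\lambda$ with $\lambda_0=1$. They are indexed by $(k^\times)^n$. The Lie algebras $L_\lambda$ are finitely presented by Proposition~\ref{prop:pres}, and Statement {\bf 1} is Theorem~\ref{th:env}.

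An affine map which permutes $\Sigma$ has rational coefficients, so it preserves or reverses the order of $\Sigma$. In the second case it would be a reflection, exchanging the first gap of $\Sigma$, of length $1$, with the last, of length $2^{n-1}$. This is impossible, so the map is the identity. By Theorem~\ref{th:class}, $L_\lambda \cong L_\mu$ implies $\lambda=\kappa\mu$, and $\kappa=1$ because $\lambda_0=\mu_0=1$. This proves Statement {\bf 2}.
\end{proof}

\subsection{Some Consequences}

Ordinary Lie algebras, regarded as differential graded Lie algebras in degree zero, are quasi-isomorphic only if they are isomorphic. Thus we have the following.

\begin{corollary}
Over every field of characteristic zero, Theorem~\ref{th:cprw} becomes false if $L^\wedge$ and $(L')^\wedge$ are replaced by $L$ and $L'$. This is so even for finitely presented Lie algebras concentrated in degree zero.
\end{corollary}

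In characteristic zero, $L$ is the Lie algebra of primitive elements of the Hopf algebra $\U L$. Transporting coproducts along the isomorphisms of Theorem~\ref{th:env}, we obtain a statement about Hopf algebras.

\begin{corollary}
There is a finitely presented augmented $k$-algebra which carries a family, indexed by $k^\times$, of pairwise non-isomorphic connected cocommutative Hopf algebra structures.
\end{corollary}

The enveloping algebra does not detect the field of definition either.

\begin{corollary}
There is a finitely presented complex Lie algebra which cannot be defined over $\overline{\mathbb Q}$, although its enveloping algebra is defined over $\mathbb Q$.
\end{corollary}

\begin{proof}
Take $L(t)$ as in Example~\ref{ex:two}, with $t \in \mathbb C$ transcendental. Its enveloping algebra is isomorphic to $\U L(1)$, which is defined over $\mathbb Q$. Twisting $L(t)$ by an automorphism $\tau$ of $\mathbb C$ gives $L(\tau t)$. If $L(t)$ were defined over $\overline{\mathbb Q}$, we would have $\tau t \in \{t,t^{-1}\}$ for all $\tau$ fixing $\overline{\mathbb Q}$. But there is such a $\tau$ with $\tau t=t+1$.
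\end{proof}

Finally, the parameter $\lambda$ is also invisible to finite dimensional approximations.

\begin{proposition}
\label{prop:quot}
For a fixed $\Sigma$, the Lie algebras $L_\lambda$ all have the same finite dimensional quotients.
\end{proposition}

\begin{proof}
Let $\eta: L_\lambda \to Q$ be a surjection onto a finite dimensional Lie algebra, and choose $0 \neq p \in k[z]$ with $p(\ad \eta(Z))=0$. By the Chinese remainder theorem, there is an $f \in k[z]$ which is prime to $p$ and has $f(a)=\mu_a/\lambda_a$ for $a \in \Sigma$. By Proposition~\ref{prop:pres}, there is a homomorphism $L_\mu \to L_\lambda$ which takes $y(x)$ to $y(x) \otimes f$ and fixes the other generators. Since $f(\ad\eta(Z))$ has an inverse which is a polynomial in $\ad\eta(Z)$, the image of the composite $L_\mu \to Q$ contains each $\eta(y(x))$. So this composite is surjective.
\end{proof}

\section{Finite Dimensional Lie Algebras}
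\label{sec:finite}

In this section we prove Theorem~\ref{th:finite}. The PBW splitting shows that a deformation of a Lie algebra is trivial to first order whenever it is trivial on enveloping algebras. In finite dimensions, first order trivializations can be integrated.

We use two standard facts about Gelfand-Kirillov dimension (see~\cite{KL}). If $\dim L=n$, then $\U L$ is a domain of Gelfand-Kirillov dimension $n$. A proper quotient of a domain of Gelfand-Kirillov dimension $n$ has dimension at most $n-1$.

\begin{proof}[Proof of Theorem~\ref{th:finite}]
We may assume that $A=\U H$ for a Lie algebra $H$ with basis $h_1,\dots,h_n$. Every finite dimensional $L$ with $\U L \cong A$ then has dimension $n$. Let $A_m \subset A$ be the span of the products of at most $m$ elements of $H$. The group $GL_n$ acts on $\Hom(\Lambda^2k^n,k^n)$, and the isomorphism classes of $n$-dimensional Lie algebras are the orbits of Lie brackets.

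Let $X_m$ be the affine variety of triples $(c,x,p)$, where

{\bf 1.} $c$ is a Lie bracket on $k^n$;

{\bf 2.} $x: k^n \to A_m$ is a linear map with $[x(u),x(v)]=x(c(u,v))$;

{\bf 3.} $p=(p_1,\dots,p_n)$ is a list of non-commutative polynomials of degree at most $m$ in $n$ variables, such that $p_j$ takes the value $h_j$ on the images under $x$ of the standard basis vectors.

\noindent
A point of $X_m$ gives a surjection $\U(k^n,c) \to A$, which is an isomorphism by the two facts above. Conversely, every finite dimensional $L$ with $\U L \cong A$ comes from a point of some $X_m$. So it is enough to show that the image of the projection $q: (c,x,p) \mapsto c$ meets only finitely many orbits for each $m$. By Noetherian induction, it is enough to show that every irreducible closed subset $Y \subset X_m$ has a dense open subset which $q$ maps into one orbit.

Let $(\dot c,\dot x,\dot p)$ be a tangent vector to $Y$ at $(c,x,p)$. Differentiating Condition {\bf 2} gives
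$$[\dot x(u),x(v)]+[x(u),\dot x(v)] = \dot x(c(u,v))+x(\dot c(u,v)).$$
Identify $A$ with $\U(k^n,c)$ by means of $x$, and apply the map $\pi$ of Proposition~\ref{prop:pbw}. With $\xi=\pi \circ \dot x \in \End(k^n)$, we obtain
$$\dot c(u,v)=c(\xi u,v)+c(u,\xi v)-\xi c(u,v).$$
In other words, $\dot c$ is tangent to the orbit of $c$.

Let $e$ be the largest dimension of an orbit meeting $q(Y)$. Let $Y^\circ \subset Y$ be the dense open set of smooth points whose images have orbits of dimension $e$. By the previous paragraph, the differential of the map
$$GL_n \times Y^\circ \to \Hom(\Lambda^2k^n,k^n), \qquad (g,y) \mapsto g \cdot q(y),$$
has rank at most $e$ everywhere. Since the characteristic is zero, the closure $V$ of its image has dimension at most $e$. But $V$ is irreducible and contains an orbit $O$ of dimension $e$. Hence $O$ is open in $V$, and $Y^\circ \cap q^{-1}(O)$ is the required dense open subset.
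\end{proof}

\begin{remark}
The family $L_\lambda$ is also trivial to first order. If $\lambda_a$ is deformed to $\lambda_a(1+\varepsilon f(a))$, with $f \in k[z]$ and $\varepsilon^2=0$, then the substitution $y(x) \mapsto y(x) \otimes (1+\varepsilon f)$ trivializes the deformation. What fails is the integration, because $1+tf$ is not a unit of $k[z]$ when $t \in k^\times$ and $f$ is not constant.
\end{remark}

\section{Locally Finite Elements}
\label{sec:last}

It remains to prove Lemma~\ref{lem:tech}, which says that the locally finite elements of $L_\lambda$ span
$$\fk_0=\fs \oplus kT \oplus L^{(-1)}.$$

\begin{proof}[Proof of Lemma~\ref{lem:tech}]
We first check that $\fk_0$ is spanned by locally finite elements. The operator $\ad T$ is diagonalizable, and each $\ad D_a$ is locally nilpotent. The $\fs$-module $L_\lambda$ is a sum of finite dimensional submodules, since this is true of $\fk$ and of $N$, and hence of the free Lie algebra $F$. So the elements of $\fs$ are locally finite as well.

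Now let $x \notin \fk_0$. We must show that $x$ is not locally finite. Let $x_j \in L^{(j)}$ be the non-zero homogeneous component of $x$ of highest degree. Then $j \geq 0$, and there are two cases.

Suppose that $j=0$. Then $x_0=s+\alpha Z+\beta T$ with $s \in \fs$ and $\alpha \neq 0$. Let $0 \neq u \in W$. The component of $(\ad x)^m u$ in $L^{(1)}=W \otimes k[z]$ is $(\ad x_0)^m u$. As a polynomial in $z$, it has leading term $\alpha^m u \otimes z^m$. Hence the elements $(\ad x)^m u$ are linearly independent.

Suppose that $j \geq 1$. Choose a basis of $N$, and embed $F$ in the free associative algebra on this basis. Since $N$ is infinite dimensional, there is a basis element $v$ which does not occur in $x_j$. The component of $(\ad x)^m v$ of degree $1+mj$ is
$$(\ad x_j)^m v=\sum_{i=0}^m (-1)^{i}\binom{m}{i}\, x_j^{m-i}\, v\, x_j^{i},$$
and there are no components of higher degree. Only the summand with $i=0$ involves words ending in the letter $v$. That summand is $x_j^m v$, which is non-zero because a free associative algebra is a domain. Thus $(\ad x)^m v$ has highest degree exactly $1+mj$, and these elements are again linearly independent.
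\end{proof}

\end{document}
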